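\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T_R}
\newcommand{\bbZ}{\mathbb Z_R}
\newcommand{\bbK}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{{\rm e}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Superdiffusion of a passive tracer]{Superdiffusion of a passive tracer in a two dimensional Navier--Stokes flow at thermal equilibrium}
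\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle transported by the stationary solution of the two dimensional Navier--Stokes equations with thermal noise and a fixed ultraviolet cut-off. We prove that in infinite volume its mean square displacement is asymptotic to $\frac12(\sqrt{17}-1)\,t\sqrt{\Theta\log t/\pi}$, where $\Theta$ is the temperature, and that the rescaled trajectory converges to a Brownian motion. The viscosity is arbitrary, the nonlinearity is not assumed to be weak, and the molecular diffusivity may vanish. This establishes, for this model, the anomalous law of self-diffusion predicted by Wainwright, Alder and Gass and by Forster, Nelson and Stephen. We also determine the growth of the diffusivity with the size of a periodic box, and show that a passive scalar homogenizes to a deterministic heat equation. The proof rests on a recursive construction of correctors in the Wiener chaos.
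\end{abstract}

\maketitle

\section{Introduction}

An incompressible fluid at temperature $\Theta>0$ on the torus $\bbT=(\bbR/R\mathbb Z)^2$ is described by the stochastic Navier--Stokes equations (N.S.E.)
\begin{equation}\label{nse}
\partial_tu+\Pi(u\cdot\nabla u)=\nu\Delta u+\sqrt{2\nu\Theta}\,(-\Delta)^{1/2}\Pi\dot W .
\end{equation}
Here $\nu>0$, $\dot W$ is a vector valued space-time white noise, and $\Pi$ is the orthogonal projection onto divergence free fields whose wave vectors satisfy $0<|k|\le1$. The cut-off represents the molecular scale and stays fixed. This is the equilibrium model of Forster, Nelson and Stephen \cite{FNS}. We take its stationary solution and follow the tracer
\begin{equation}\label{tracer}
dx(t)=u(t,x(t))\,dt+\sqrt{2\kappa}\,dB(t),\qquad x(0)=0,
\end{equation}
where $\kappa\ge0$ and $B$ is a planar Brownian motion independent of $u$. For $\kappa=0$ the tracer is a particle of the fluid.

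Komorowski, Peszat and Szarek \cite{KPS} proved the central limit theorem, with the normalization $\sqrt t$, for a tracer in a stochastic Navier--Stokes flow on a fixed torus. Their argument uses a spectral gap. In a large volume no uniform gap is available, and the normalization itself is expected to change. Alder and Wainwright \cite{AW} discovered numerically that the velocity correlations of a tagged particle in a planar fluid decay too slowly to be integrable. The mode coupling and renormalization group arguments of \cite{WAG,FNS} amount to the equations
\begin{equation}\label{rg}
\frac{d\nu_{\rm eff}}{d\log t}=\frac{\Theta}{32\pi\nu_{\rm eff}},\qquad
\frac{dD}{d\log t}=\frac{\Theta}{8\pi(\nu_{\rm eff}+D)}
\end{equation}
for the viscosity and the diffusivity observed at time $t$. They predict that $\nu_{\rm eff}^2\sim\Theta\log t/(16\pi)$ and that $D/\nu_{\rm eff}$ tends to the positive root of $\sigma(1+\sigma)=4$. See \cite{LF,Choi} for numerical studies of this regime.

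Our purpose is to prove this prediction for the tracer. Let
\begin{equation}\label{D}
D(t):=\frac{\sqrt{17}-1}{2}\sqrt{\frac{\Theta\log t}{16\pi}} .
\end{equation}
Part 1) of Theorem \ref{main} states that
$$
\bbE|x(t)|^2\sim4t\,D(t\wedge R^2),\qquad\mbox{as }t\wedge R\to+\infty .
$$
The right hand side depends neither on $\nu$ nor on $\kappa$. Part 2) is the corresponding invariance principle. Part 3) concerns a single realization of the flow: with probability tending to one, a macroscopic drop of dye spreads according to the heat equation, also when $\kappa=0$.

The invariant measure of \eqref{nse} is Gaussian, so the generator acts on the Wiener chaos. For each Fourier mode of the velocity, or of the position of the tracer, with a small wave vector $p$ we construct a {\em corrector}. It turns the mode into an approximate eigenfunction with eigenvalue $-\ga|p|^2$, see Section \ref{sec4}. The corrector at $p$ is built from those at much larger wave vectors, and the numbers $\ga$ obey a discrete version of \eqref{rg}.

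The difficulty is that for the velocity modes the relative error passes from scale to scale as an average. It does not grow, but neither does it decay, so one run of the recursion gives only the order of magnitude. We therefore run it twice. The small scale problem can be solved almost exactly, at the price of leaving a band of scales untreated. The first run fills this band, and the second run then starts from a small error, see Section \ref{sec-seed}. For the tracer modes the error contracts to a multiple of that of the velocity modes. Thus the small scale problem for the tracer, which is degenerate when $\kappa=0$, never has to be solved.

Logarithmic superdiffusion of a tracer has been proved for prescribed random drifts and $\kappa>0$. For the curl of the Gaussian free field, successively sharper bounds were obtained in \cite{TV,CHT,CMOW}. The exact asymptotics and a quenched invariance principle are due to Armstrong, Bou-Rabee and Kuusi \cite{ABK}. Feltes and Weber \cite{FW} treated a drift evolving by the linear stochastic heat equation, and found the order $\sqrt{\log t}$ in the sense of the Laplace transform, up to lower order factors. In these models the relaxation of the drift is given. In \eqref{nse} it is produced by the nonlinearity, and it enters the constant in \eqref{D}. The emergence of Fick's law from thermal advection is discussed in \cite{DFV}. The velocity field of \eqref{nse} has been studied at weak coupling in \cite{CK,JP,KRYZ}.

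The method belongs to the line of work started in \cite{LY,Yau}; see \cite{KLO}. Solving the corrector equation by repeatedly applying the creation part of the generator, with a renormalized diagonal operator in the denominator, is an idea of Cannizzaro, Gubinelli and Toninelli \cite{CGT}. Cannizzaro, Moulard and Toninelli \cite{CMT} developed it into a superdiffusive limit theorem at fixed coupling for the stochastic Burgers equation, whose diffusivity grows like $(\log t)^{2/3}$; see also \cite{CKM,Mou}. We do not use the results of these papers. We know of no earlier limit theorem with superdiffusive scaling for a tracer in a solution of the N.S.E.

\section{Preliminaries}

The change of time $t\mapsto\sqrt\Theta\,t$, with a rescaling of $u$, $\nu$ and $\kappa$, reduces everything to $\Theta=1$. We assume this in all proofs. Constants $C,c>0$ may depend on $\nu$ and $\kappa$, but never on $R$.

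\subsection{Fourier modes}

Let $\bbZ:=(2\pi/R)\mathbb Z^2$ and $\bbK:=\{k\in\bbZ:0<|k|\le1\}$. Put $k^\perp:=(-k_2,k_1)$ and $p\times q:=p^\perp\cdot q$. We write
$$
u(x)=\frac1R\sum_{k\in\bbK}i\frac{k^\perp}{|k|}z_k\e^{ik\cdot x},\quad z_{-k}=\bar z_k,\qquad\mbox{and}\qquad y_k(x):=\e^{-ik\cdot x},\quad k\in\bbZ.
$$
Taking the curl of \eqref{nse} gives a finite system
$$
dz_k=\Big(-\nu|k|^2z_k+\frac1R\sum_{p+q=k}V_0(p,q)z_pz_q\Big)dt+\sqrt{2\nu}\,|k|\,dW_k ,
$$
where $W_k=\overline{W_{-k}}$ are standard complex Brownian motions. Moreover
$u\cdot\nabla y_k=R^{-1}\sum_qV_1(k-q,q)z_qy_{k-q}$. The coefficients are
\begin{equation}\label{V}
V_0(p,q):=\frac{(p\times q)(|q|^2-|p|^2)}{2|p||q||p+q|},\qquad V_1(p,q):=\frac{q\times p}{|q|},\qquad |V_s(p,q)|\le|p+q| .
\end{equation}
The nonlinear drift preserves the energy and the Lebesgue measure. Hence solutions are global, and the law $\mu$ under which the $z_k$ are standard complex Gaussian variables, independent except for $z_{-k}=\bar z_k$, is invariant. We always take $u(0)$ with law $\mu$.

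By homogeneity the law of $x(\cdot)-x(0)$ does not depend on $x(0)$. So we may take $x(0)$ uniform on $\bbT$ and independent of $u$. Then $Y(t):=(u(t),x(t)\bmod R)$ is a stationary diffusion. We denote its generator by $\cL$ and its transition semigroup by $P_t$.

\subsection{Particles and the generator}

Let $\cH_0:=L^2(\mu)$ and $\cH_1:=L^2(\mu\otimes R^{-2}dx)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm in both spaces.

A {\em particle} is a pair $\al=(s,p)$. Either $s=0$ and $p\in\bbK$, and we put $e_\al:=z_p$, or $s=1$ and $p\in\bbZ$, and we put $e_\al:=y_p$. We call $s$ the type, $p$ the momentum, $|p|$ the modulus and
$$
\ell_\al=\ell(p):=\log(1/|p|)
$$
the {\em level} of $\al$. Let $c_{0,p}:=\partial/\partial z_p$, so that $c_{0,p}^*=z_p-c_{0,-p}$. Let $c_{1,p}^*:\cH_0\to\cH_1$ be multiplication by $y_p$. Its adjoint is $c_{1,p}$, and we set $c_{1,p}=0$ on $\cH_0$.

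A {\em configuration} is a finite multiset of particles, at most one of which is of type $1$. We identify it with the Wick monomial $c_{\al_1}^*\cdots c_{\al_n}^*1$. The configurations with $s$ particles of type $1$ form an orthogonal basis of $\cH_s$. A {\em vector} is a finite linear combination of configurations, and it is {\em real} if its coefficients are real. Configurations with two particles are called {\em pairs}. The Wick product $F\diamond G$ is the bilinear extension of the union of multisets. If no particle occurs in both $F$ and $G$, then $\|F\diamond G\|=\|F\|\|G\|$.

We have $V_0(-p,-q)=V_0(p,q)$, and $V_0(k_1,k_2)+V_0(k_2,k_3)+V_0(k_3,k_1)=0$ whenever $k_1+k_2+k_3=0$. Substituting $z_q=c_{0,q}^*+c_{0,-q}$ and using these identities, we find
\begin{equation}\label{gen}
\begin{aligned}
\cL&=-S+A,\qquad A=A_+-A_+^*,\qquad S=\sum_{s,p}\nu_s|p|^2c_{s,p}^*c_{s,p},\\
A_+&=\frac1R\sum_{s,k,q}V_s(k-q,q)\,c_{s,k-q}^*c_{0,q}^*c_{s,k},
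\end{aligned}
\end{equation}
where $\nu_0:=\nu$ and $\nu_1:=\kappa$. Thus $A_+$ splits a particle into two and $A_+^*$ merges two particles into one. Both conserve the total momentum. A term of $A_+$, or its adjoint, is called a {\em triad} with {\em legs} $k$, $q$ and $k-q$. Only triads with nonzero legs occur. We write $\hL$ for $\cL$ followed by the projection onto configurations with at least two particles.

Let $\cE$ multiply a configuration by the sum of the squared moduli of all its particles. Put
$$
\|F\|_{\pm1}:=\|S^{\pm1/2}F\|,\qquad\|F\|_{-1,T}:=\|(S+T^{-1})^{-1/2}F\|,\qquad\|F\|_\cE:=\|\cE^{1/2}F\|.
$$
Consider a configuration with at most $n$ particles and total momentum $p$, which contains a particle of modulus at least $2|p|$. On such a configuration
\begin{equation}\label{ES}
\cE\le CnS,
\end{equation}
even if $\kappa=0$. Indeed, the modulus of the particle of type $1$ is at most twice the sum of the other moduli.

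\subsection{Lattice sums}

The disc of radius $\La$ contains at most $CR^2\La^2$ nonzero points of $\bbZ$. Therefore, for every non-increasing $\varphi\ge0$ and every $a$,
\begin{equation}\label{count}
\frac1{R^2}\sum_{q\in\bbK}\varphi(|q|)\le C\int_0^1\varphi(r)\,r\,dr,\qquad\frac1{R^2}\sum_{a\le\ell(q)<a+1}\frac1{|q|^2}\le C .
\end{equation}
Throughout the paper
$$
g(\ell):=\sqrt{\frac{\ell}{8\pi}},\qquad\ell^\flat:=\ell-\ell^{1/10},\qquad\sigma_0:=1,\qquad\sigma_1:=\frac{\sqrt{17}-1}2 .
$$
Thus $D(t)=\sigma_1g(\frac12\log t)$. Let $\omega$ be a Lipschitz function on the circle with mean $\bar\omega$. Comparing the sum with an integral on each dyadic annulus, we get for $1\le a\le b\le\log R$
\begin{equation}\label{riem}
\frac1{R^2}\sum_{a\le\ell(q)<b}\frac{\omega(q/|q|)}{g(\ell(q))|q|^2}=8\bar\omega\,[g(b)-g(a)]+O(1).
\end{equation}
The error depends only on the Lipschitz norm of $\omega$.

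\section{Formulation of the main results}

\begin{theorem}\label{main}
Fix $\nu,\Theta>0$ and $\kappa\ge0$. Let $u$ be the stationary solution of \eqref{nse}, let $x(\cdot)$ solve \eqref{tracer}, and let $D$ be given by \eqref{D}. In parts 2) and 3) suppose that $N\to+\infty$, that $\la_N^2/(ND(N))\to1$, and that $R=R_N$ satisfies $R_N/\la_N\to+\infty$. Then the following hold.
\begin{enumerate}
\item[1)] (Mean square displacement) For $i,j=1,2$,
$$
\lim_{t\wedge R\to+\infty}\frac{\bbE[x_i(t)x_j(t)]}{2t\,D(t\wedge R^2)}=\delta_{ij}.
$$
\item[2)] (Invariance principle) The processes $x(Nt)/\la_N$, $t\ge0$, converge in law in the space $C([0,+\infty);\bbR^2)$ to $\sqrt2$ times a standard Brownian motion.
\item[3)] (Homogenization) Let $\theta_0,\phi\in C_c^\infty(\bbR^2)$, and regard $\theta_0(\cdot/\la_N)$ and $\phi(\cdot/\la_N)$ as functions on $\bbT$. Let $\theta$ solve
$$
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad\theta(0,x)=\theta_0(x/\la_N).
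$$
Then for every $t\ge0$
$$
\frac1{\la_N^2}\int_{\bbT}\theta(Nt,x)\phi(x/\la_N)\,dx\longrightarrow\int_{\bbR^2}\phi\,\e^{t\Delta}\theta_0\,dx\qquad\mbox{in }L^2(\bbP).
$$
\end{enumerate}
\end{theorem}

Letting $t\to+\infty$ first in part 1) shows that the effective diffusivity on a large torus is asymptotic to $\sigma_1\sqrt{\Theta\log R/(8\pi)}$. The opposite order of limits describes the whole plane.

\begin{corollary}
The laws of $x(\cdot)$ are tight as $R\to+\infty$. Under every limit point,
$$
\bbE|x(t)|^2\sim\frac{\sqrt{17}-1}2\,t\sqrt{\frac{\Theta\log t}\pi},\qquad t\to+\infty,
$$
and the conclusion of part 2) holds.
\end{corollary}
\begin{proof}
The variable $u(t,x(t))$ has the law of $u(0,0)$, so it is Gaussian with bounded variance. Hence $\bbE|x(t)-x(s)|^4\le C|t-s|^2$ for $|t-s|\le1$, uniformly in $R$. This gives tightness and the convergence of second moments, and the first claim follows from part 1). For the second, choose $R_N\ge N$ along the subsequence so that the law of $x(N\cdot)/\la_N$ is within $1/N$ of its limit in the Prokhorov metric.
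\end{proof}

The convergence in part 3) cannot be strong in $x$ when $\kappa=0$, because the $L^2$ norm of $\theta$ is then conserved. Part 1) is the integrated form of the predicted tail $1/(t\sqrt{\log t})$ of the velocity autocorrelation. We do not prove that tail pointwise in $t$.

\section{Correctors and their properties}\label{sec4}

This section states the two results on which Theorem \ref{main} depends. Their proofs are given in Section \ref{sec6}.

Let $\al=(s,p)$ be a particle of finite level $\ell\ge1$. We write $A_+e_\al=f_\al+h_\al$, where $f_\al$ retains the pairs in which both particles have level at most $\ell^\flat$. In the pairs of $h_\al$ both moduli are at most $2|p|\exp(\ell^{1/10})$.

\begin{definition}
{\rm A {\em corrector} for $\al$ is a real vector $\chi_\al\in\cH_s$ whose configurations have total momentum $p$ and consist of between $2$ and $2\ell$ particles, all of level at most $\ell^\flat$. Its {\em rate}, {\em residual} and, when $\ga_\al>0$, {\em relative error} are}
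$$
\ga_\al:=\nu_s+\frac{\langle f_\al,\chi_\al\rangle}{|p|^2},\qquad r_\al:=f_\al+\hL\chi_\al,\qquad\rho_\al:=\frac{\|r_\al\|_{-1}}{\sqrt{\ga_\al}\,|p|}.
$$
\end{definition}

The one particle component of $\cL\chi_\al$ is $-\langle f_\al,\chi_\al\rangle e_\al$. Therefore
\begin{equation}\label{eigen}
\cL(e_\al+\chi_\al)=-\ga_\al|p|^2e_\al+h_\al+r_\al .
\end{equation}
By antisymmetry of $A$ we have $\|\chi_\al\|_1^2=\langle\chi_\al,f_\al-r_\al\rangle$. Also $S\ge\nu\exp(-2\ell^\flat)$ on the configurations of $\chi_\al$. Hence
\begin{equation}\label{size}
\|\chi_\al\|_1\le(1+\rho_\al)\sqrt{\ga_\al}\,|p|,\qquad\|\chi_\al\|\le C(1+\rho_\al)\sqrt{\ga_\al}\,\exp(-\ell^{1/10}).
\end{equation}

Correctors of single particles allow us to invert $\hL$ approximately on pairs. Let $f\in\cH_s$ be a combination of pairs of total momentum $p$. Suppose that every particle $\beta$ occurring in $f$ has a corrector with $\ga_\beta>0$, and denote its momentum by $q_\beta$. Let $\Gamma$ multiply the pair $\{\beta,\beta'\}$ by $\ga_\beta|q_\beta|^2+\ga_{\beta'}|q_{\beta'}|^2$. Define
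\begin{equation}\label{G}
F:=\Gamma^{-1}f,\qquad\cG f:=F+\sum_\beta\chi_\beta\diamond c_\beta F,\qquad w_\beta:=|q_\beta|^2\|c_\beta F\|^2 .
\end{equation}
Note that
\begin{equation}\label{sumw}
\sum_\beta\ga_\beta w_\beta=\langle f,\Gamma^{-1}f\rangle=\langle f,\cG f\rangle .
\end{equation}

\begin{proposition}\label{pairs}
There exist $L_*$ and $C$ with the following property. Suppose that $L\ge L_*$ and that every particle $\beta$ of $f$ satisfies
$$
L\le\ell_\beta<+\infty,\qquad|q_\beta|\ge2|p|,\qquad0<\ga_\beta\le\ell_\beta,\qquad\rho_\beta\le\rho^*.
$$
Then
\begin{equation}\label{pairest}
\|f+\hL\cG f\|_{-1}\le\Big(\sum_\beta\rho_\beta^2\ga_\beta w_\beta\Big)^{1/2}+C\Big(1+\frac{\rho^*}L\Big)\Big(\sum_\beta\ell_\beta^{1/10}w_\beta\Big)^{1/2}.
\end{equation}
\end{proposition}

It is essential that the first term on the right has the constant $1$.

\begin{theorem}\label{corr}
For every $\eps>0$ there exist $L\ge L_*$ and $C_\eps$ such that, for every $R$, all particles $\al=(s,p)$ with $L\le\ell_\al<+\infty$ have correctors satisfying:
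\begin{enumerate}
\item[1)] $C_\eps^{-1}g(\ell_\al)\le\ga_\al\le\min\{C_\eps g(\ell_\al),\ell_\al\}$ and $\rho_\al\le C_\eps$,
\item[2)] $\ga_\al/g(\ell_\al)\to\sigma_s$ as $\ell_\al\to+\infty$,
\item[3)] $\limsup\rho_\al\le\eps$ as $\ell_\al\to+\infty$.
\end{enumerate}
Both limits are uniform in $R$ and in the direction of $p$.
\end{theorem}

\section{Proof of Theorem \ref{main}}

We fix $\eps\in(0,1)$ and the correctors of Theorem \ref{corr}. Terms $o(1)$ and constants $C_\eps$ may depend on $\eps$. Constants $C$ do not.

\subsection{Proof of part 1)}\label{sec51}

Let $\ell_*:=\frac12\log(t\wedge R^2)$ and $D:=\sigma_1g(\ell_*)$. For a unit vector $\mathbf n$ put
$$
v:=\mathbf n\cdot u(x)=\frac iR\sum_{q\in\bbK}\frac{q\times\mathbf n}{|q|}z_qy_{-q}.
$$
This is a combination of pairs of total momentum $0$. Let $f$ be its part with $L\le\ell(q)<\ell_*^\flat$, and let $\psi:=\cG f$. By \eqref{count},
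\begin{equation}\label{vf}
\|v-f\|_{-1,t}^2\le C(L+\ell_*^{1/10})=o(D).
\end{equation}
By \eqref{riem} and parts 1), 2) of Theorem \ref{corr},
$$
\langle f,\psi\rangle=\frac1{R^2}\sum_{L\le\ell(q)<\ell_*^\flat}\frac{(q\times\mathbf n)^2}{(\ga_{0,q}+\ga_{1,-q})|q|^4}
=\Big(\frac4{1+\sigma_1}+o(1)\Big)g(\ell_*)=(1+o(1))D .
$$
The weights $w_\beta$ of the particles with level in $[a,a+1)$ add up to at most $C_\eps/a$. So the last sum in \eqref{pairest} is $o(D)$, and bounded levels contribute $o(D)$ to the first one. The function $\cL\psi$ has mean zero, so it has no component along $y_0=1$, and $\cL\psi=\hL\psi$. Proposition \ref{pairs} gives
$$
\|f+\cL\psi\|_{-1}\le(\eps+o(1))\sqrt D .
$$
Since $\|\psi\|_1^2=\langle f,\psi\rangle-{\rm Re}\,\langle\psi,f+\cL\psi\rangle$, and all particles of $\psi$ have level below $\ell_*^\flat$, we conclude that
\begin{equation}\label{psi}
\|\psi\|_1^2=(1+O(\eps)+o(1))D,\qquad\|\psi\|^2\le Ct\exp(-\ell_*^{1/10}).
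\end{equation}

Let $M(s):=\psi(Y(s))-\psi(Y(0))-\int_0^s\cL\psi(Y(r))dr$. It is a martingale with stationary increments, and $\bbE|M(s)|^2=2s\|\psi\|_1^2$. We have
\begin{equation}\label{decomp}
\mathbf n\cdot(x(s)-x(0))=M(s)+E(s)+\psi(Y(0))-\psi(Y(s)),
\end{equation}
where $E(s):=\int_0^s(v+\cL\psi)(Y(r))dr+\sqrt{2\kappa}\,\mathbf n\cdot B(s)$. By \eqref{vf} and Lemma \ref{KV},
\begin{equation}\label{Eest}
\bbE\sup_{s\le t}|E(s)|^2\le C(\eps^2+o(1))\,tD .
\end{equation}
Hence $\bbE[\mathbf n\cdot(x(t)-x(0))]^2=(1+O(\eps)+o(1))\,2tD$. As $\eps$ and $\mathbf n$ are arbitrary, part 1) follows.\qed

\subsection{The transition semigroup at large scales}

From now on $D:=D(N)$. We shall also need two tracers that move in the same flow, with independent Brownian motions. Their generator is $\cL^{(2)}=\cL+u(x_2)\cdot\nabla_{x_2}+\kappa\Delta_{x_2}$, where $\cL$ acts on $(u,x_1)$. We keep the notation $P_t$, $S$, $Y$, and use the invariant probability $\mu\otimes R^{-4}dx_1dx_2$.

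\begin{lemma}\label{semi}
Fix $K\ge1$. Let $F$ be a trigonometric polynomial in the positions of one or two tracers, whose frequencies $p$ in each position satisfy $K^{-1}\le\la_N|p|\le K$. Then, uniformly in $F$,
$$
\sup_{t\le KN}\|P_tF-\e^{tD\Delta}F\|\le o(1)\|F\| .
$$
\end{lemma}
\begin{proof}
We treat two tracers. For one tracer, omit everything that involves $x_2$. Constants may depend on $K$. Write $F=\sum_py_p(x_1)F_p(x_2)$ and set
$$
G=G[F]:=\sum_p\chi_{1,p}(u,x_1)F_p(x_2).
$$
Let $G'$ be defined with the roles of $x_1$ and $x_2$ exchanged, and let $F^\sharp:=F+G+G'$. The terms of $G$ are orthogonal. So by \eqref{size}, $\|G\|\le\tau\|F\|$ for large $N$, where $\tau:=\exp(-(\log N)^{1/20})$.

By \eqref{eigen}, the function $H[F]:=\cL^{(2)}F^\sharp-(D\Delta F)^\sharp$ is the sum of
\begin{align*}
H_1&:=\sum_p\big[(D-\ga_{1,p})|p|^2y_p+h_{1,p}+r_{1,p}\big]F_p,\\
H_2&:=u(x_2)\cdot\nabla_{x_2}G+\kappa\Delta_{x_2}G-G[D\Delta F],
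\end{align*}
and of the two analogous terms with $x_1$ and $x_2$ exchanged. We claim that
\begin{equation}\label{H}
N\|H[F]\|_{-1,N}^2\le C(\eps^2+o(1))\|F\|^2 .
\end{equation}

We have $|p|^2\le C/(ND)$ and $\ga_{1,p}=(1+o(1))D$. By \eqref{count}, $\|h_{1,p}\|_{-1,N}^2\le C(\log N)^{1/10}|p|^2$. Also $\|r_{1,p}\|_{-1}^2\le(\eps^2+o(1))D|p|^2$. The terms of $H_1$ are orthogonal, so $H_1$ obeys \eqref{H}.

The last two terms of $H_2$ have norm at most $C\tau\|F\|/N$. For the first one write $G=\sum_ky_k(x_2)G_k$. Here $|k|\le\La:=K/\la_N$, and $G$ has at most $n:=2\log N$ particles of type $0$. Then
$$
u(x_2)\cdot\nabla_{x_2}G=\frac1R\sum_{k,q}\frac{q\times k}{|q|}\,y_{k-q}(x_2)\,(c_{0,q}^*+c_{0,-q})G_k .
$$
Each frequency in $x_2$ arises from at most $CR^2\La^2$ values of $k$. Therefore the part with $c_{0,-q}$ has norm at most $C\La^2\sqrt n\|G\|$. Test the part with $c_{0,q}^*$ against a vector $Z$ with at most $n+1$ particles of type $0$. The result is bounded by
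$$
\La\|G\|\Big(\frac1{R^2}\sum_q\frac1{|q|^2+N^{-1}}\Big)^{1/2}\Big(\sum_q(|q|^2+N^{-1})\|c_{0,q}Z\|^2\Big)^{1/2},
$$
which is at most $C\La\log N\,\|G\|\,\|(S+N^{-1})^{1/2}Z\|$. Since $N\La^2\to0$ and $\tau\log N\to0$, this proves \eqref{H}.

Apply It\^o's formula to $(F_s)^\sharp(Y(s))$, where $F_s:=\e^{(t-s)D\Delta}F$, and condition on $Y(0)$. We obtain
$$
P_tF^\sharp-(\e^{tD\Delta}F)^\sharp=\bbE\Big[\int_0^tH[F_s](Y(s))\,ds\,\Big|\,Y(0)\Big].
$$
By Lemma \ref{KV} and \eqref{H}, the right hand side has norm at most $C(\eps+o(1))\|F\|$. Removing the two symbols $\sharp$ costs at most $4\tau\|F\|$. The resulting quantity does not depend on $\eps$, so the lemma follows.
\end{proof}

\subsection{Proof of part 2)}

Let $\xi\ne0$, and let $p\in\bbZ$ be nearest to $\xi/\la_N$. Then $\la_Np\to\xi$. By stationarity and Lemma \ref{semi}, for $s<t$,
$$
\bbE\big[\e^{-ip\cdot(x(Nt)-x(Ns))}\,\big|\,Y(r),\,r\le Ns\big]=(\bar y_pP_{N(t-s)}y_p)(Y(Ns))\longrightarrow\e^{-(t-s)|\xi|^2}
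$$
in $L^2(\bbP)$. By part 1) we may replace $p$ by $\xi/\la_N$ on the left. Successive conditioning gives the convergence of finite dimensional distributions.

The increments are stationary, so it remains to prove tightness on $[0,1]$ of $X(s):=\mathbf n\cdot(x(Ns)-x(0))/\la_N$. Fix $\eta>0$ and an integer $m$. Divide $[0,1]$ into $J:=m\lceil\log N\rceil^2$ equal intervals. By \eqref{four}, the probability that $X$ oscillates by more than $\eta$ on one of them is at most
$$
CJ\,\frac{(N\log N/J)^2}{\eta^4\la_N^4}\le\frac{C\log N}{\eta^4J}\longrightarrow0 .
$$
Use \eqref{decomp} with $t=N$ to write $X=\tilde M+\tilde E$, where $\tilde M(s):=M(Ns)/\la_N$. By \eqref{psi} we have $J\|\psi\|^2=o(N)$. Together with \eqref{Eest} this gives
$$
\limsup_{N\to+\infty}\bbE\max_{j\le J}|\tilde E(j/J)|^2\le C\eps^2 .
$$
Doob's inequality for the submartingale $(|\tilde M|-\eta)_+^2$ yields
$$
\bbP\Big[\sup_{s\le1/m}|\tilde M(s)|>2\eta\Big]\le\frac2{\eta^2}\Big\{\bbE(|X(1/m)|-\eta)_+^2+\bbE|\tilde E(1/m)|^2\Big\}.
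$$
The variables $X(1/m)$ converge in law, together with their second moments, to $\sqrt{2/m}\,Z$, where $Z$ is standard normal. So their squares are uniformly integrable. Combining these bounds,
$$
\limsup_{N\to+\infty}\bbP\Big[\max_{i<m}\sup_{0\le s\le1/m}|X(\tfrac im+s)-X(\tfrac im)|>5\eta\Big]\le\frac{Cm}{\eta^2}\Big\{\eps^2+\bbE\big(\sqrt{2/m}\,|Z|-\eta\big)_+^2\Big\}.
$$
Let $\eps\to0$ and then $m\to+\infty$. The right hand side tends to $0$, which proves tightness.\qed

\subsection{Proof of part 3)}

Let $I_N$ be the random variable in the statement, and put $\theta^N:=\theta_0(\cdot/\la_N)$, $\phi^N:=\phi(\cdot/\la_N)$. Given $u$, the equation for $\theta$ is the forward Kolmogorov equation of the tracer. Hence
$$
\bbE I_N=\frac{R^2}{\la_N^2}\langle\theta^N,P_{Nt}\phi^N\rangle,\qquad\bbE I_N^2=\frac{R^4}{\la_N^4}\langle\theta^N\otimes\theta^N,P_{Nt}(\phi^N\otimes\phi^N)\rangle .
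$$
The norms of $\theta^N$ and $\phi^N$ are of order $\la_N/R$. Let $\phi_K^N$ be the part of $\phi^N$ with frequencies in $K^{-1}\le\la_N|p|\le K$. By convergence of Riemann sums, $\limsup_N(R/\la_N)\|\phi^N-\phi_K^N\|$ tends to $0$ as $K\to+\infty$. Both $P_{Nt}$ and $\e^{NtD\Delta}$ are contractions. Lemma \ref{semi} therefore lets us replace the former by the latter in both formulas, with an error $o(1)$. Thus $\bbE I_N$ converges to $\int\phi\,\e^{t\Delta}\theta_0\,dx$, and $\bbE I_N^2$ converges to its square.\qed

\section{Proof of the results from Section \ref{sec4}}\label{sec6}

\subsection{Proof of Proposition \ref{pairs}}

The two particles of a pair in $f$ are distinct, their levels differ by less than $1$, and each determines the other. Write $F=\sum_{j\ge L-1}F_j$, where $F_j$ contains the pairs whose lower level lies in $[j,j+1)$.

\subsubsection*{One range of levels}
Fix $j$ and put
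$$
\La:=\e^{-j},\qquad\La':=\La\exp(j^{1/10}-2).
$$
We take $L_*$ so large that $\La'>2\La$. Call a particle {\em soft} if its modulus is at most $\La$. All particles $\beta$ of $F_j$ are soft, and all particles of their correctors have modulus at least $\La'$.

Let $G_j:=\sum_\beta\chi_\beta\diamond c_\beta F_j$. Each of its configurations has at most $2j+5$ particles. Exactly one of them is soft, and it determines $\beta$. So the terms of $G_j$ are orthogonal, and \eqref{size} gives
\begin{equation}\label{Gj}
\|G_j\|_1\le C(1+\rho^*)\sqrt j\,\Big(\sum_{\beta\ {\rm in}\ F_j}w_\beta\Big)^{1/2}.
\end{equation}

Let $A^\La$ be the part of $A$ formed by the triads with a leg of modulus at most $\La$. Let $Q^j$ project onto configurations without soft particles. The operator $A-A^\La$ does not touch the soft particle, and $(-S+A-A^\La)\chi_\beta=Q^j\hL\chi_\beta$. Hence
$$
\cL G_j=\sum_\beta(Q^j\hL\chi_\beta)\diamond c_\beta F_j-\sum_\beta\chi_\beta\diamond Sc_\beta F_j+A^\La G_j .
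$$
The middle term has $\|\cdot\|_{-1}$ norm at most $C(\La/\La')^2\|G_j\|_1$. Lemma \ref{soft} bounds the component of $A^\La G_j$ on configurations that contain a particle of modulus at least $\La'$.

Any other configuration of $A^\La G_j$ arises from a triad that annihilates all particles of a configuration of $\chi_\beta$. That configuration must be a pair, and it is merged into $\beta$. So the remaining component of $A^\La G_j$ equals
$$
-\sum_\beta\langle f_\beta,\chi_\beta\rangle\,e_\beta\diamond c_\beta F_j=(S-\Gamma)F_j .
$$
On the other hand, $\hL F_j=-SF_j+\sum_\beta(f_\beta+h_\beta)\diamond c_\beta F_j$, and $Q^jf_\beta=f_\beta$. Adding up,
\begin{equation}\label{ident}
\Gamma F_j+\hL(F_j+G_j)=\sum_\beta(Q^jr_\beta)\diamond c_\beta F_j+\sum_\beta h_\beta\diamond c_\beta F_j+Z_j,
\end{equation}
where $\|Z_j\|_{-1}\le Cj^3\exp(-j^{1/10})\|G_j\|_1$.

\subsubsection*{Summation over $j$}
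The left hand sides of \eqref{ident} add up to $f+\hL\cG f$. By \eqref{Gj} and the Cauchy--Schwarz inequality,
$$
\sum_j\|Z_j\|_{-1}\le\frac{C(1+\rho^*)}L\Big(\sum_\beta w_\beta\Big)^{1/2}.
$$

In every configuration of $(Q^jr_\beta)\diamond c_\beta F_j$, the partner of $\beta$ is the unique particle of smallest modulus. So these terms involve disjoint sets of configurations for different $\beta$, whatever the values of $j$. Adding a particle does not decrease $S$. Therefore
$$
\Big\|\sum_{j,\beta}(Q^jr_\beta)\diamond c_\beta F_j\Big\|_{-1}^2\le\sum_\beta\|r_\beta\|_{-1}^2\|c_\beta F\|^2=\sum_\beta\rho_\beta^2\ga_\beta w_\beta .
$$

Finally, test $\sum_\beta h_\beta\diamond c_\beta F$ against a vector $H$. We may assume that the configurations of $H$ have three particles and total momentum $p$, and contain a particle of modulus at least $2|p|$. For $\beta=(s,k)$, the sum of $R^{-2}(|q|^2+|k|^2)^{-1}$ over $0<|q|\le2|k|\exp(\ell_\beta^{1/10})$ is at most $C\ell_\beta^{1/10}$. So by \eqref{V} the scalar product is bounded by
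$$
C\sum_{\beta=(s,k)}\big(\ell_\beta^{1/10}w_\beta\big)^{1/2}\Big(\sum_q(|q|^2+|k|^2)\|c_{s,k-q}c_{0,q}H\|^2\Big)^{1/2}\le C\Big(\sum_\beta\ell_\beta^{1/10}w_\beta\Big)^{1/2}\|H\|_\cE .
$$
By \eqref{ES}, $\|H\|_\cE\le C\|H\|_1$. This completes the proof.\qed

\subsection{The recursion}

Let $f_\al^{\ge a}$ be the part of $f_\al$ in which both particles have level at least $a$. Put $f_\al^{<a}:=f_\al-f_\al^{\ge a}$ and $f_\al^{[a,b)}:=f_\al^{\ge a}-f_\al^{\ge b}$. By \eqref{V} and \eqref{count},
\begin{equation}\label{fest}
\|f_\al^{<a}\|_{-1}^2\le C(1+a)|p|^2,\qquad\|f_\al^{[a,b)}\|_{-1}^2\le C(1+b-a)|p|^2 .
\end{equation}

Fix $L$. A {\em seed} for a particle $\al=(s,p)$ with $L\le\ell_\al<+\infty$ is a real vector $\chi_\al^0\in\cH_s$ whose configurations have total momentum $p$ and consist of between $2$ and $2L$ particles, all of level at most $L^\flat$. We put
$$
\ga_\al^0:=\nu_s+|p|^{-2}\langle f_\al,\chi_\al^0\rangle,\qquad r_\al^0:=f_\al^{<L}+\hL\chi_\al^0 .
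$$

\begin{proposition}\label{rec}
For every $K\ge1$ there exist $L_K\ge L_*$ and $C_K$ with the following property. Let $L\ge L_K$ and $0\le\delta_0\le\delta_1<+\infty$. Suppose that, for every $R$, all particles $\al=(s,p)$ with $L\le\ell_\al<+\infty$ have seeds such that
\begin{equation}\label{seed}
K^{-1}g(L)\le\ga_\al^0\le Kg(L),\qquad\|r_\al^0\|_{-1}\le\delta_sL^{1/4}|p| .
\end{equation}
Then the formula
\begin{equation}\label{defchi}
\chi_\al:=\chi_\al^0+\cG f_\al^{\ge L}
\end{equation}
defines correctors by induction on the level. Uniformly in $R$ they satisfy:
\begin{enumerate}
\item[1)] $(19K)^{-1}\le\ga_\al/g(\ell_\al)\le19K$ and $\ga_\al\le\ell_\al$,
\item[2)] $\ga_\al/g(\ell_\al)\to\sigma_s$ as $\ell_\al\to+\infty$,
\item[3)] $\rho_\al\le C_K(\delta_s+L^{-1/5})$,
\item[4)] $\limsup\rho_\al\le C_K(\delta_0+L^{-1/5})$ as $\ell_\al\to+\infty$, for both types.
\end{enumerate}
\end{proposition}

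\begin{proof}
Write $\ell=\ell_\al$. The particles of $f_\al^{\ge L}$ have levels in $[L,\ell^\flat]$, and $\ell^\flat\le\ell-1$. So the induction is legitimate and $\chi_\al$ is a corrector. We have
\begin{equation}\label{recur}
\ga_\al=\ga_\al^0+|p|^{-2}\langle f_\al^{\ge L},\Gamma^{-1}f_\al^{\ge L}\rangle>0,\qquad r_\al=r_\al^0+f_\al^{\ge L}+\hL\cG f_\al^{\ge L}.
\end{equation}
If $\al$ is of type $0$, only particles of type $0$ are involved.

\medskip
{\em Proof of 1).} Put $\zeta_\al:=\ga_\al/g(\ell)$. For $q$ such that both $\ell(q)$ and $\ell(p-q)$ lie in $[L,\ell^\flat]$, let
$$
\pi_\al(q):=\frac{(2-s)V_s(p-q,q)^2}{R^2|p|^2g(\ell)\,\big[g(\ell(q))|q|^2+g(\ell(p-q))|p-q|^2\big]} .
$$
The factor $2-s$ accounts for the two orderings of a pair of type $0$ particles. The first identity in \eqref{recur} reads
\begin{equation}\label{zeta}
\zeta_\al=\frac{\ga_\al^0}{g(\ell)}+\sum_q\frac{\pi_\al(q)}{\tilde\zeta_\al(q)},
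\end{equation}
where $\tilde\zeta_\al(q)$ is a convex combination of $\zeta_{0,q}$ and $\zeta_{s,p-q}$ with weights $\frac12+O(\exp(-\ell^{1/10}))$.

If $\varphi$ is the angle between $p$ and $q$, then \eqref{V} gives
$$
(2-s)V_s(p-q,q)^2=|p|^2\big[\omega_s(\varphi)+O(|p|/|q|)\big],\qquad\omega_0=\tfrac12\sin^22\varphi,\quad\omega_1=\sin^2\varphi .
$$
The means of $\omega_0$ and $\omega_1$ are $1/4$ and $1/2$. Also $g(\ell)-g(\ell^\flat)=O(1)$. Thus, by \eqref{riem},
\begin{equation}\label{mass}
\sum_q\pi_\al(q)=(1+s)\big(1-\sqrt{L/\ell}\big)+O(\ell^{-1/2}),
\end{equation}
with an absolute constant in the error.

The first term in \eqref{zeta} lies between $K^{-1}\sqrt{L/\ell}$ and $K\sqrt{L/\ell}$. Let $s=0$, and suppose that $(2K)^{-1}\le\zeta\le2K$ at lower levels. Then
$$
\frac1{2K}\Big(1+\frac{\sqrt L-C}{\sqrt\ell}\Big)\le\zeta_\al\le2K-K\,\frac{\sqrt L-2C}{\sqrt\ell}.
$$
So for large $L$ these bounds hold at all levels. For $s=1$ it follows that $\tilde\zeta_\al\ge(6K)^{-1}$, whence $\zeta_\al\le19K$. Then $\tilde\zeta_\al\le19K$, and \eqref{zeta}, \eqref{mass} give $\zeta_\al\ge(19K)^{-1}$. The bound $\ga_\al\le\ell$ follows if $L_K$ is large.

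\medskip
{\em Proof of 2).} Let $\zeta_s^+$ and $\zeta_s^-$ be the upper and lower limits of $\zeta_\al$ as $\ell\to+\infty$, over all $R$ and all particles of type $s$. The mass that $\pi_\al$ gives to a bounded range of levels tends to $0$. Hence \eqref{zeta} implies $\zeta_0^+\le1/\zeta_0^-$ and $\zeta_0^-\ge1/\zeta_0^+$. Thus $\zeta_0^+\zeta_0^-=1$.

Suppose that $\zeta_0^+>1$. Take tori and particles $\al_n$ of type $0$, with levels $\ell_n\to+\infty$, such that $\zeta_{\al_n}\to\zeta_0^+$. The upper bound is then asymptotically attained in \eqref{zeta}. This forces $\zeta_{0,q}\to\zeta_0^-$ in $\pi_{\al_n}$-measure. By \eqref{riem}, $\pi_{\al_n}$ gives mass at least $c$ to the levels above $\ell_n/2$. So there are particles $\beta_n$ on the same tori, with levels in $[\ell_n/2,\ell_n]$, such that $\zeta_{\beta_n}\to\zeta_0^-$. By the same reasoning, $\zeta_{0,q}\to\zeta_0^+$ in $\pi_{\beta_n}$-measure.

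However, the minimum of two rotations of $\omega_0$ has mean at least $c$. Applying \eqref{riem} on the levels $[\ell_n/8,\ell_n/4)$, we get $\sum_q\min\{\pi_{\al_n}(q),\pi_{\beta_n}(q)\}\ge c$. This is a contradiction, so $\zeta_0^\pm=1$.

For $s=1$ we now obtain $\zeta_1^+(1+\zeta_1^-)\le4\le\zeta_1^-(1+\zeta_1^+)$. Hence $\zeta_1^+=\zeta_1^-$, and the common value is the positive root $\sigma_1$ of $\sigma(1+\sigma)=4$.

\medskip
{\em Proof of 3).} Constants may now depend on $K$. Let $w_\beta$ be the weights \eqref{G} for $f=f_\al^{\ge L}$. By 1), \eqref{V} and \eqref{count},
\begin{equation}\label{west}
\sum_{a\le\ell_\beta<a+1}w_\beta\le\frac{C|p|^2}a,\qquad a\ge L.
\end{equation}
Put $\varpi_\al(\beta):=\ga_\beta w_\beta/(\ga_\al|p|^2)$. By \eqref{sumw} and \eqref{recur},
$$
\sum_\beta\varpi_\al(\beta)=1-\ga_\al^0/\ga_\al\le1 .
$$
Fix $R$ and $s$. Let $\rho^*$ be the maximum of $\rho_\al$ over the finitely many particles of type at most $s$. For these particles, Proposition \ref{pairs} and \eqref{seed}, \eqref{recur}, \eqref{west} give
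\begin{equation}\label{rho}
\rho_\al\le\Big(\sum_\beta\varpi_\al(\beta)\rho_\beta^2\Big)^{1/2}+b\Big(\frac L\ell\Big)^{1/5},\qquad b:=C\Big[\delta_s+L^{-1/5}\Big(1+\frac{\rho^*}L\Big)\Big].
\end{equation}

Let $a_i:=(1+\eta)^iL$. If $a_i\le\ell<a_{i+1}$, then by \eqref{west} the weights $\varpi_\al(\beta)$ with $\ell_\beta\ge a_i$ add up to at most $C(\eta+1/L)$. We choose $\eta$ and $L_K$, depending on $K$, so that this is at most $1/2$. Let $\varrho_i$ be the maximum of $\rho_\al$ over the levels below $a_i$, with $\varrho_0:=0$. If $\varrho_{i+1}>\varrho_i$, then \eqref{rho} yields
$$
\varrho_{i+1}\le\Big(\frac{\varrho_{i+1}^2+\varrho_i^2}2\Big)^{1/2}+b(1+\eta)^{-i/5}\le\frac34\varrho_{i+1}+\frac14\varrho_i+b(1+\eta)^{-i/5}.
$$
So in all cases $\varrho_{i+1}-\varrho_i\le4b(1+\eta)^{-i/5}$. Summing over $i$ gives $\rho^*\le Cb$. For large $L_K$ the term of $b$ containing $\rho^*$ can be absorbed, and 3) follows.

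\medskip
{\em Proof of 4).} For type $0$ this is contained in 3). Let $\al$ be of type $1$. Each pair in $f_\al^{\ge L}$ has one particle of each type, and their rates are comparable by 1). So the weights $\varpi_\al(\beta)$ of type $1$ particles add up to at most $1-c$. The weight of any bounded range of levels tends to $0$ as $\ell\to+\infty$. Let $\bar\rho$ be the upper limit of $\rho_\al$ for type $1$. It is finite by 3), and \eqref{rho} gives
$$
\bar\rho^2\le(1-c)\bar\rho^2+C(\delta_0+L^{-1/5})^2 .
$$
This proves 4).
\end{proof}

\subsection{The first run}\label{sec-first}

For large $L$ define the {\em simple seed} $\chi_\al^0:=a_\al f_\al^{[1,2)}$, where $a_\al$ is chosen so that $\ga_\al^0=g(L)$. The existence of $\al$ implies $R\ge\e^L$, so $\|f_\al^{[1,2)}\|^2$ lies between $c|p|^2$ and $C|p|^2$. Thus $|a_\al|\le C\sqrt L$. By Lemma \ref{soft} with $\La=1$ and $\La'=\e^{-3}$, we have $\|\hL\chi_\al^0\|_{-1}\le C\sqrt L|p|$. In view of \eqref{fest}, simple seeds satisfy \eqref{seed} with $K=1$ and $\delta_0=\delta_1=CL^{1/4}$.

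We apply Proposition \ref{rec} once with these seeds and a fixed large value $L=L^\circ$. We obtain correctors at all finite levels $\ell_\al\ge L^\circ$, with
\begin{equation}\label{first}
c\sqrt{\ell_\al}\le\ga_\al\le C\sqrt{\ell_\al},\qquad\rho_\al\le C .
\end{equation}
Let $\cG^\circ$ be the operator \eqref{G} built from them.

\subsection{Seeds with a small error}\label{sec-seed}

In this subsection $L$ is large, $\al=(0,p)$ has level at least $L$, and all vectors belong to $\cH_0$. Constants do not depend on $L$. Put
$$
L':=L-L^{9/10},\qquad L'':=L^\flat-1 .
$$
We first solve the problem with source below the level $L'$. The argument is a variant of the truncation of the chaos expansion in \cite{LY}, in which we truncate the levels as well.

\begin{lemma}\label{exact}
There is a seed $\chi'$ for $\al$ such that $\|f_\al^{<L'}+\hL\chi'\|_{-1}\le|p|$.
\end{lemma}
\begin{proof}
Let $m_*:=\lfloor L^{2/3}\rfloor$. Let $Q_m$ project onto the configurations of total momentum $p$ that have between $2$ and $m+2$ particles, all of level at most $L'+1+mL^{1/6}$. For $m\le m_*$ these levels do not exceed $L^\flat$. Let $Q$ project onto all configurations with at least two particles. For $m\le m_*$ and $G=Q_mG$ we have
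\begin{equation}\label{ab}
\|QAG\|_{-1}\le b\|G\|_1,\qquad\|(Q-Q_{m+1})AG\|_{-1}\le\tau\|G\|_1,
\end{equation}
where $b:=C\sqrt L$ and $\tau:=CL^3\exp(-L^{1/6})$.

Indeed, every configuration of $QAG$ contains a particle of $G$ that the triad has not touched, and its level is at most $L'+1+mL^{1/6}$. The first bound thus follows from Lemma \ref{sector}, applied to $A_+$ and to its adjoint. A configuration of $(Q-Q_{m+1})AG$ contains also a newly created particle of level above $L'+1+(m+1)L^{1/6}$. So the second bound follows from Lemma \ref{soft} with $\La/\La'=\exp(-L^{1/6})$.

Put $f:=f_\al^{<L'}$, so that $Q_0f=f$. The operator $-Q_{m_*}\cL Q_{m_*}$ is real and coercive on the finite dimensional range of $Q_{m_*}$. Hence there is a real $\chi'$ in this range with $Q_{m_*}\cL\chi'=-f$. It is a seed, and $\|\chi'\|_1\le\|f\|_{-1}\le C\sqrt L|p|$.

Let $T_m:=\|(1-Q_m)\chi'\|_1^2$ and $d_m:=\|(Q_m-Q_{m-1})\chi'\|_1$. For $1\le m<m_*$, test the equation against $(1-Q_m)\chi'$. Using the antisymmetry of $A$ and then \eqref{ab}, we get
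$$
T_m=\langle(1-Q_m)\chi',AQ_m\chi'\rangle\le b\,d_md_{m+1}+2\tau\|\chi'\|_1^2\le\frac b2(T_{m-1}-T_{m+1})+2\tau\|\chi'\|_1^2 .
$$
Since $T_{m+1}\le T_m$, it follows that
$$
T_{m+1}\le\frac b{b+2}\,T_{m-1}+\frac{4\tau}{b+2}\|\chi'\|_1^2 .
$$
As $m_*/b\ge cL^{1/6}$, iteration gives $T_{m_*-1}\le C\exp(-cL^{1/6})\|\chi'\|_1^2$. Finally, $f+\hL\chi'=(Q-Q_{m_*})A\chi'$. By \eqref{ab} its $\|\cdot\|_{-1}$ norm is at most $\tau\|\chi'\|_1+b\sqrt{T_{m_*-1}}$, which is less than $|p|$ for large $L$.
\end{proof}

The band of levels between $L'$ and $L$ is too wide to be neglected. We treat it with the correctors of the first run.

\begin{proposition}\label{good}
There exist $K$ and $C$ such that for all large $L$ the vectors
$$
\chi_\al^0:=\chi'+\cG^\circ f_\al^{[L',L'')}
$$
are seeds that satisfy \eqref{seed} with $\delta_0=CL^{-1/20}$.
\end{proposition}
\begin{proof}
The conditions on the levels and on the number of particles hold by construction. For $L^\circ\le a<L''$, Proposition \ref{pairs}, \eqref{first} and \eqref{west} give
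\begin{equation}\label{band}
\|f_\al^{[a,L'')}+\hL\cG^\circ f_\al^{[a,L'')}\|_{-1}^2\le C|p|^2\sum_{a-1\le j\le L}j^{-1/2}.
\end{equation}
For $a=L'$ the sum is at most $CL^{2/5}$. By \eqref{fest}, $\|f_\al^{[L'',L)}\|_{-1}\le CL^{1/20}|p|$. Together with Lemma \ref{exact} this yields
\begin{equation}\label{r0}
\|r_\al^0\|_{-1}\le CL^{1/5}|p|,
\end{equation}
which is the second condition in \eqref{seed}.

To estimate $\ga_\al^0$ we compare $\chi^0:=\chi_\al^0$ with $\psi:=\cG^\circ f_\al^{[L^\circ,L'')}$. Put $f:=f_\al^{<L}$ and $r:=f+\hL\psi$. By \eqref{first}, \eqref{riem}, \eqref{fest} and \eqref{band},
$$
c\sqrt L\le|p|^{-2}\langle f,\psi\rangle\le C\sqrt L,\qquad\|r\|_{-1}\le CL^{1/4}|p| .
$$
Since $\|\psi\|_1^2=\langle\psi,f-r\rangle$, also $\|\psi\|_1\le CL^{1/4}|p|$.

Let $\mathcal J$ multiply a configuration with $n$ particles by $(-1)^n$. It commutes with $S$ and anticommutes with $A$, so $\mathcal J\cL$ is symmetric. Moreover $\mathcal Jf=f$. The identity $\langle\mathcal J\psi,\hL\chi^0\rangle=\langle\hL\psi,\mathcal J\chi^0\rangle$ therefore reads
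$$
\langle f,\chi^0\rangle-\langle f,\psi\rangle=\langle r,\mathcal J\chi^0\rangle-\langle\mathcal J\psi,r_\al^0\rangle .
$$
Let $X:=\|\chi^0\|_1/|p|$. From $\|\chi^0\|_1^2=\langle\chi^0,f-r_\al^0\rangle$ and \eqref{r0} we get
\begin{equation}\label{X}
\big|X^2-|p|^{-2}\langle f,\chi^0\rangle\big|\le CL^{1/5}X .
\end{equation}
Combining the last two displays,
$$
\big|X^2-|p|^{-2}\langle f,\psi\rangle\big|\le CL^{1/4}X+CL^{9/20}.
$$
For large $L$ this forces $cL^{1/4}\le X\le CL^{1/4}$. By \eqref{X}, $\ga_\al^0=\nu+|p|^{-2}\langle f,\chi^0\rangle$ then lies between $c\sqrt L$ and $C\sqrt L$.
\end{proof}

\subsection{Proof of Theorem \ref{corr}}

Let $K$ be the constant of Proposition \ref{good}. For $L\ge L_K$ large, take the seeds of that proposition for the particles of type $0$. For the particles of type $1$ take the simple seeds of Section \ref{sec-first}. Then \eqref{seed} holds with $\delta_0=CL^{-1/20}$ and $\delta_1=CL^{1/4}$. Since $K$ does not depend on $L$, we can choose $L$ so large that $C_K(\delta_0+L^{-1/5})\le\eps$. Proposition \ref{rec} now gives all three assertions.\qed

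\appendix

\section{Estimates of the antisymmetric part of the generator}

Both lemmas start from the following consequence of \eqref{V} and \eqref{gen}:
\begin{equation}\label{basic}
|\langle G,A_+F\rangle|\le\frac1R\sum_{s,k,q}|k|\,\big|\langle c_{s,k-q}c_{0,q}G,c_{s,k}F\rangle\big| .
\end{equation}

\begin{lemma}\label{soft}
Let $0<\La\le1$, and let $A^\La$ be the part of $A$ formed by the triads with a leg of modulus at most $\La$. Suppose that every configuration of $F$ and of $G$ has at most $n$ particles, has total momentum of modulus at most $\La'/2$, and contains a particle of modulus at least $\La'$. Then
$$
|\langle G,A^\La F\rangle|\le Cn^2\Big(1+\log\frac1\La\Big)^{1/2}\frac\La{\La'}\,\|F\|_1\|G\|_1 .
$$
\end{lemma}
\begin{proof}
The hypotheses are symmetric in $F$ and $G$, so it suffices to consider $A_+$. For a given $k$, at most $CR^2\La^2$ triads have $|q|\le\La$ or $|k-q|\le\La$. By the Cauchy--Schwarz inequality, their contribution to \eqref{basic} is at most
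$$
C\La\|F\|_\cE\Big(\sum_{s,p,q}\|c_{s,p}c_{0,q}G\|^2\Big)^{1/2}\le Cn\La\|F\|_\cE\|G\| .
$$
In the remaining triads $|k|\le\La<|q|\le1$. They contribute at most
$$
\La\Big(\sum_{s,k}\|c_{s,k}F\|^2\Big)^{1/2}\Big(\frac1{R^2}\sum_{\La<|q|\le1}\frac1{|q|^2}\Big)^{1/2}\Big(\sum_{s,p,q}|q|^2\|c_{s,p}c_{0,q}G\|^2\Big)^{1/2},
$$
which is bounded by $Cn\La(1+\log(1/\La))^{1/2}\|F\|\|G\|_\cE$. To conclude, use $\La'\|F\|\le\|F\|_\cE\le C\sqrt n\|F\|_1$, see \eqref{ES}, and the same inequalities for $G$.
\end{proof}

In the next lemma it matters that the constant contains the sum $n+L$ and not the product $nL$.

\begin{lemma}\label{sector}
Let $F,G\in\cH_0$ and $L\ge1$. Suppose that $\cE\ge\e^{-2L}$ on the configurations of $F$, and that those of $G$ have at most $n$ particles. Then
$$
|\langle G,A_+F\rangle|\le C\sqrt{n+L}\,\|F\|_1\|G\|_1 .
$$
\end{lemma}
\begin{proof}
Expand the scalar products in \eqref{basic} in the orthonormal basis of normalized configurations $\eta$. Let $E$ be the value of $\cE$ on $\eta$. With $p=k-q$ put
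$$
E':=E+|p|^2+|q|^2,\qquad U(p,q,\eta):=\frac{|p|^2|q|^2}{E'}+\frac{E'}{n^2}.
$$
For a configuration with momenta $k_i$ and $\cE=E'$, the sum of $|k_i|^2|k_j|^2/E'+E'/n^2$ over $i\ne j$ is at most $2E'$. Therefore
$$
\sum_{p,q,\eta}U(p,q,\eta)\,|\langle\eta,c_{0,p}c_{0,q}G\rangle|^2\le2\|G\|_\cE^2 .
$$
By the Cauchy--Schwarz inequality it suffices to show that $R^{-2}\sum_qU(k-q,q,\eta)^{-1}\le C(n+L)$ whenever $E_1:=E+|k|^2\ge\e^{-2L}$.

Let $r:=\min\{|p|,|q|\}$. Then $E_1/4\le E'\le3(E_1+r^2)$. So $U$ is bounded below by a constant multiple of $r^4/(E_1+r^2)+E_1/n^2$, which increases with $r$. By \eqref{count}, the sum is at most
$$
C\int_0^{+\infty}\frac{r\,dr}{r^4/(2E_1)+E_1/n^2}+C\int_{\sqrt{E_1}\wedge1}^1\frac{dr}r\le C(n+L).\qedhere
$$
\end{proof}

\section{Semimartingale estimates}

The following is the standard forward--backward martingale bound, cf.\ Chapter 2 of \cite{KLO}. It holds for one or two tracers.

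\begin{lemma}\label{KV}
Let $s\mapsto H_s$ be a $C^1$ curve in a finite dimensional space of vectors. Then
$$
\bbE\sup_{t\le T}\Big|\int_0^tH_s(Y(s))\,ds\Big|^2\le C\int_0^T\|H_s\|_{-1,T}^2\,ds .
$$
Moreover, for $T\ge2$,
\begin{equation}\label{four}
\bbE\sup_{t\le T}|x(t)-x(0)|^4\le C(T\log T)^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $G_s:=(S+T^{-1})^{-1}H_s$, so that $H_s=G_s/T+SG_s$. The first term is handled by stationarity and the Cauchy--Schwarz inequality. The reversed process $Y(T-\cdot)$ is the stationary diffusion with generator $-S-A$. Apply It\^o's formula to $G$ along $Y$ and along the reversed process, and add the results. The boundary terms, the time derivatives and the terms with $A$ cancel, and we get
$$
2\int_0^tSG_s(Y(s))\,ds=M(t)+\hat M(T)-\hat M(T-t).
$$
Here $M$ and $\hat M$ are martingales in the forward and backward filtrations, and
$$
\bbE|M(T)|^2=\bbE|\hat M(T)|^2=2\int_0^T\|G_s\|_1^2\,ds .
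$$
Doob's inequality gives the first assertion.

For \eqref{four} take $H=v$ from Section \ref{sec51}. By \eqref{count}, $\|v\|_{-1,T}^2\le C\log T$. The variable $G(Y(s))$ is Gaussian. The density of the quadratic variation of either martingale is a constant plus a sum of squares of Gaussian variables, so its $L^2$ norm is comparable to its mean. The Burkholder--Davis--Gundy inequality now yields \eqref{four}.
\end{proof}

\end{document}
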